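\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{a4wide,amssymb,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\bz}{\mathbf z}
\newcommand{\bv}{\mathbf v}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
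\newcommand{\diver}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Singular Burgers equation in the whole space]{Multidimensional stochastic Burgers equation with singular noise in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Burgers system on $\R^2$ driven by additive space-time white noise has a unique global solution. Neither the noise nor the initial condition is a gradient, neither decays at infinity, and there is no damping. The same holds on $\R^d$, $d\ge2$, for spatially homogeneous noise whose Ornstein--Uhlenbeck process is at most logarithmically correlated. The solution has finite moments of all orders and is the limit of classical solutions, without renormalisation.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the global solvability of the system
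\begin{equation}\label{eq1}
\left\{\begin{array}{ll}
\partial_tu+u\cdot\nabla u=\nu\Delta u+\xi,&t>0,\ x\in\R^d,\\
u(0,x)=u_0(x),&x\in\R^d.
\end{array}\right.
\end{equation}
Here $d\ge2$, $\nu>0$, the unknown takes values in $\R^d$, and $\xi$ is a Gaussian noise which is white in time and homogeneous in space. The main example is space-time white noise in dimension two. No gradient structure is assumed. We refer to Bec and Khanin \cite{BK} for the role of \eqref{eq1} in the theory of turbulence.

In dimension one, global solutions with space-time white noise were constructed by Da Prato, Debussche and Temam \cite{DDT} and by Bertini, Cancrini and Jona-Lasinio \cite{BCJ}; see also Gy\"ongy and Nualart \cite{GN}. Homogeneous noise on the line is treated in \cite{DGR,PR,ZZZ}, and smooth homogeneous gradient noise on $\R^2$ and $\R^3$ in \cite{Dun}. These works concern scalar equations, or systems which reduce to one.

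For non-gradient fields there is no Hopf--Cole transformation, no energy identity and no known invariant measure. The available tool is the maximum principle, used by Kiselev and Ladyzhenskaya \cite{KL} in the deterministic case. Brze\'zniak, Goldys and Neklyudov \cite{BGN} applied it to \eqref{eq1}. They obtained global $L^p$ solutions, $p>d$, on the torus and on $\R^d$, when the noise has four spatial derivatives in $L^{2p}$. Unbounded deterministic data were studied by Unterberger \cite{Unt}. The recent paper \cite{BDZZ} treats randomised $L^2$ data on the three-dimensional torus with a scalar multiplicative noise, and surveys the subject. In all of these results the solution is a function.

With white noise in the plane, $u(t)$ is a distribution, so the maximum principle cannot be applied to it. Local solutions of related singular systems on compact spaces are known \cite{ZZ,BBF}. The closest global result is due to Hairer and Rosati \cite{HR}. It concerns the Navier--Stokes equations on the two-dimensional torus, where an energy estimate is available. Comparison arguments give global bounds for the scalar generalised parabolic Anderson model in finite volume \cite{CFW,ES}. We know of no published global result for \eqref{eq1} in the singular non-gradient case.

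Our main result is Theorem \ref{thm:main}. It states that \eqref{eq1} has a unique global solution on $\R^d$ whenever the spectral density of the noise is $O(|k|^{2-d})$ and analytic in a strip. The initial condition is any distribution of regularity $-1/4$ which grows more slowly than every positive power of $|x|$. The solution stays in this class, has finite moments, and is the limit of the classical solutions driven by mollified noise. White noise in dimension three is not covered.

The core of the proof is Theorem \ref{thm:torus}: on a torus of side $L$, up to any fixed time, the solution is of size $L^{o(1)}$. It rests on three ideas. First, we write $u=w+Z(t,x,w)$, where $Z(\cdot,\cdot,V)$ is the response to the noise in a frame moving with the constant velocity $V$. By Galilean invariance, a large $V$ does not increase the size of $Z$. Second, we replace the maximum of $|w|^2/2$ by $\mu\log\int\exp(|w|^2/2\mu)$. This quantity dissipates enough to show that a solution of size $M$ needs a time $c/\log(ML)$ to double. That estimate alone gives the bound $L^{\exp(Ct)-1}$, which is too weak for passing to infinite volume at large times. Third, we localise the functional and let $\mu$ depend on the noise in short, independent time intervals. Large fluctuations are present somewhere at all times, but they rarely recur near a given point. This improves the doubling time to $c/\log M$.

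Several ingredients have precedents. A frequency threshold depending on the size of the solution, a form bound of Anderson type and the resulting logarithmic Gronwall argument appear in \cite{HR}. Stochastic objects indexed by a frozen value of the solution were used by Otto and Weber \cite{OW}, and objects adapted to a large field by Bringmann and Cao \cite{BC}. The local theory uses the paracontrolled calculus of \cite{GIP,CC}. Periodic approximation and exponential weights are used in the spirit of \cite{MW,HL}.

\section{Formulation of the problem and some auxiliary facts}

Put $\br x=(1+|x|^2)^{1/2}$. Let $\dot W$ be an $\R^d$-valued white noise on $\R\times\R^d$, and let $\xi=\sigma(D)\dot W$, where $\sigma(D)$ is a Fourier multiplier in space.

\begin{assumption}\label{ass}
The matrix function $\sigma$ is real and even on $\R^d$. For some $r_0\in(0,\frac12]$ it is holomorphic near the strip $|\operatorname{Im}k|\le r_0$, where it satisfies $|\sigma(k)|\le C_\sigma\br{\operatorname{Re}k}^{1-d/2}$.
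\end{assumption}

An example is $\sigma(k)=c\br k^{1-d/2}\,\mathrm{Id}$ with any $c>0$, which gives space-time white noise for $d=2$. All constants below depend on $\sigma$ only through $r_0$ and $C_\sigma$. Passing to $\nu^{-1}u(t/\nu,x)$ multiplies $\sigma$ by a constant, so we take $\nu=1$.

For $L=2^n$ let $\dot W_L$ be the periodic extension of the restriction of $\dot W$ to $\R\times[-L/2,L/2)^d$. Put $\xi_L=\sigma(D)\dot W_L$, $\xi_\infty=\xi$ and $\xi_L^\eps=e^{\eps^2\Delta}\xi_L$. Periodic functions are regarded as functions on $\R^d$. The symbol $\int dk$ means $L^{-d}\sum_{k\in2\pi\Z^d/L}$ if $L<\infty$, and $(2\pi)^{-d}\int_{\R^d}dk$ if $L=\infty$. Our estimates of such integrals are uniform in $L$.

A \emph{weight} is a positive function with $\varpi(x)\le C\varpi(x')\exp(C|x-x'|^{1/2})$. We will use products and powers of
\[
\pi_\delta(x)=\br x^{-\delta},\qquad \varphi(x)=\exp(-\br x^{1/2}).
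\]
Let $\Delta_i$ be Littlewood--Paley blocks with symbols of Gevrey class $3/2$, and set
\[
|f|_{\infty,\varpi}=\sup_x\varpi(x)|f(x)|,\qquad |f|_{\alpha,\varpi}=\sup_{i\ge-1}2^{i\alpha}|\Delta_if|_{\infty,\varpi}.
\]
The weight is omitted when it equals $1$ or is clear from the context. We use Bony's decomposition $fg=f\prec g+f\circ g+g\prec f$, and the notation
\[
P_t=e^{t(\Delta-1)},\qquad \cI G(t)=\int_0^tP_{t-r}G(r)\,dr,\qquad \mathsf C(f,g,h)=(f\prec g)\circ h-f(g\circ h).
\]

\begin{proposition}\label{prop:besov}
Let $0<t\le T$. Estimates (i)--(iv) hold with arbitrary weights in the norms on the right and their product in the norm on the left.
\begin{enumerate}
\item[(i)] $|f\prec g|_\beta\lesssim|f|_\infty|g|_\beta$. Moreover, $|f\prec g|_{\alpha+\beta}\lesssim|f|_\alpha|g|_\beta$ if $\alpha<0$, and $|f\circ g|_{\alpha+\beta}\lesssim|f|_\alpha|g|_\beta$ if $\alpha+\beta>0$.
\item[(ii)] $|\mathsf C(f,g,h)|_{\beta+\beta'}\lesssim|f|_\alpha|g|_\beta|h|_{\beta'}$ if $0<\alpha<1$ and $\beta+\beta'<0<\alpha+\beta+\beta'$.
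\item[(iii)] $|P_tf|_\beta\lesssim t^{(\alpha-\beta)/2}|f|_\alpha$ if $\beta\ge\alpha$. Moreover, $|P_tf|_\infty\lesssim t^{\alpha/2}|f|_\alpha$ if $\alpha<0$, and $|P_tf-f|_\infty\lesssim t^{\alpha/2}|f|_\alpha$ if $0<\alpha<2$.
\item[(iv)] $|P_t(f\prec g)-f\prec P_tg|_{\beta'}\lesssim t^{(\alpha+\beta-\beta')/2}|f|_\alpha|g|_\beta$ if $\alpha<1$ and $\beta'\ge\alpha+\beta$.
\item[(v)] If $\chi_0\in C_c^\infty$ and $\sum_{m\in\Z^d}\chi_0(\cdot-m)=1$, then $|f|_{\alpha,\varpi}$ is equivalent to $\sup_m\varpi(m)|\chi_0(\cdot-m)f|_{\alpha,1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i)--(iii) see \cite{GIP}, and \cite{MW,MP} for the weighted versions. Part (v) follows from (i). The proof of (iv) is that of the unweighted estimate in \cite{CC}. On frequencies of order $2^i$, the operator $P_t$ has a kernel whose first absolute moment, taken with the factor $\exp(C|x|^{1/2})$, is $O(2^{-i}(1+4^it)^{-m})$ for every $m$. The low-frequency factor of $f$ has gradient $O(2^{i(1-\alpha)}|f|_\alpha)$. So the $i$-th term of the commutator is $O(2^{-i(\alpha+\beta)}(1+4^it)^{-m}|f|_\alpha|g|_\beta)$.
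\end{proof}

We fix once and for all
\[
\gamma=\tfrac14,\qquad s=\tfrac23,\qquad\kappa=\tfrac1{100},
\]
and take initial conditions in $\cD=\{u_0:|u_0|_{-\gamma,\pi_\delta}<\infty\text{ for all }\delta>0\}$. For vector fields put
\[
b(f,g)=f\cdot\nabla g+g\cdot\nabla f,\qquad b^\circ(f,g)=\sum_m(f_m\circ\partial_mg+g_m\circ\partial_mf).
\]
Given the noise $\xi^\eps_L$, let $z,Q_1,\dots,Q_d,y$ be the stationary solutions of
\[
(\partial_t-\Delta+1)z=\xi_L^\eps,\qquad(\partial_t-\Delta+1)Q_l=\partial_lz,\qquad(\partial_t-\Delta+1)y=-z\cdot\nabla z.
\]
Let $X_l=b^\circ(Q_l,z)$ and $X_0=b^\circ(y,z)$. We denote the collection $(z,Q,y,X)$ by $\bz_L^\eps$. In general, an \emph{enhanced noise} is such a collection $\bz$, continuous in time, which satisfies $Q_l(t)=P_tQ_l(0)+\cI(\partial_lz)(t)$. Its norm is
\[
\|\bz\|_{T,\varpi}=\sup_{0\le t\le T}\big(|z|_{-\kappa}+|X|_{-\kappa}+|Q|_{1-\kappa}+|y|_{1-\kappa}\big)+\sup_{0\le r<t\le T}\frac{|y(t)-y(r)|_\infty}{(t-r)^{s/2}},
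\]
with all spatial norms weighted by $\varpi$.

\begin{theorem}\label{thm:noise}
There are $\theta\in(0,1)$, $c>0$ and enhanced noises $\bz_L$, $L\le\infty$, such that for all $T,\delta>0$ and all large $p$, uniformly in $L$ and $\eps\in(0,1]$,
\begin{equation}\label{eq:noise1}
\E\|\bz_L\|_{T,\pi_\delta}^p\lesssim1,\qquad\E\|\bz_L-\bz_L^\eps\|^p_{T,\pi_\delta}\lesssim\eps^{\theta p}.
\end{equation}
For $L<\infty$ the same holds with the weight $1$ and an extra factor $L^d$ on the right. Moreover,
\begin{equation}\label{eq:noise2}
\E\|\bz_L-\bz_\infty\|^p_{T,\varphi}\lesssim\exp(-cp\sqrt L).
\end{equation}
\end{theorem}

\begin{proof}
We use a standard consequence of hypercontractivity and Besov embedding \cite{MWX}. Suppose that a homogeneous field $f$ lies in the Wiener chaoses of order at most three and has spectral density at most $B^2\br k^{-d-2\alpha}$. Then $\E|f|_{\alpha',\varpi}^p\lesssim B^p\int\varpi^p$ for $\alpha'<\alpha$ and large $p$. If $f$ is periodic and $\varpi=1$, the integral is taken over one period.

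Let $\lambda_k=1+|k|^2$. Up to the mollifier, the cross-spectrum of $z(t)$ and $z(r)$ is $S(k)e^{-\lambda_k|t-r|}$. Here $S=\sigma\sigma^T/(2\lambda_k)$ is real and symmetric, and $|S(k)|\lesssim\br k^{-d}$. The density of $Q_l$ is $O(\br k^{-d-2})$. The symbol of $b$ on the plane waves $ae^{ip\cdot x}$ and $a'e^{iq\cdot x}$ is
\[
\mathsf b_{p,q}(a,a')=i(q\cdot a)a'+i(p\cdot a')a.
\]
It satisfies the identity
\begin{equation}\label{eq:cancel}
\mathsf b_{k-q,q}(a,a)=i(k\cdot a)a .
\end{equation}
Taking $k=0$ and using the symmetry of $S$, we see that $z\cdot\nabla z$ and $X_1,\dots,X_d$ have mean zero.

The density of the highest chaos component of a product is bounded by a constant times the density obtained when the factors $z$ are independent. For $y$ this gives
\begin{equation}\label{eq:ydensity}
\int\frac{|k-q|^2\,|S(q)|\,|S(k-q)|}{\lambda_k(\lambda_q+\lambda_{k-q})}\,dq\le\frac1{\lambda_k}\int|S(q)||S(k-q)|\,dq\lesssim\br k^{-d-2}\log(2+|k|).
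\end{equation}
In a resonant product the two frequencies are comparable and are $\gtrsim\br k$. Hence the densities of $X_1,\dots,X_d$ and of the third chaos component of $X_0$ are bounded by a multiple of
\[
\int_{\br q\gtrsim\br k}\br q^2\br q^{-d-2}\log(2+|q|)\br q^{-d}\,dq\lesssim\br k^{-d}\log(2+|k|).
\]

The remaining part of $X_0$ lies in the first chaos. It comes from pairing the outer $z$, at frequency $q$, with one factor in $y$. It maps the mode $a'=\hat z(r,k)$ to
\[
-e^{-(\lambda_q+\lambda_{k-q})(t-r)}\,\E_a\,\mathsf b_{k-q,q}\big(\mathsf b_{k,-q}(a',a),a\big),
\]
integrated over $r<t$ and over resonant $q$. Here $a$ is a real Gaussian vector with covariance $S(q)$. We have $\mathsf b_{k,-q}(a',a)=-i(q\cdot a')a+i(k\cdot a)a'$. By \eqref{eq:cancel}, both terms contribute a factor $|k|$, so the expectation is $O(|k|\br q^{1-d}|a'|)$. Since $\int_{\br q\gtrsim\br k}|k|\br q^{-1-d}dq\lesssim1$, this component has density $O(\br k^{-d})$.

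Replacing $\eps$ by $\eps'\in[\eps/2,\eps]$ changes each kernel by a factor $O((\eps\max_i\br{q_i})^{\kappa/8})$, where the $q_i$ are the frequencies of the factors $z$. The integrals above still converge. The densities of the differences therefore obey the same bounds, multiplied by $\eps^{\kappa/4}\br k^{\kappa/2}$. This gives the rate $\eps^{\kappa/8}$ at each fixed time.

The time increments of every component of $\bz_L^\eps$ are $O(\eps^{-C}|t-r|^{1/2})$ in $L^p(\Omega)$, because $z$ is smooth in space. Interpolating between the two bounds and applying Kolmogorov's criterion makes the estimate uniform in $t\le T$, with a smaller exponent $\theta$. For the H\"older seminorm of $y$, write
\[
y(t)-y(r)=(P_{t-r}-1)y(r)-\int_r^tP_{t-r'}(z\cdot\nabla z)(r')\,dr'.
\]
The computation \eqref{eq:ydensity} now gains the factor $\min(1,\lambda_k(t-r))\le(\lambda_k(t-r))^{4/5}$. Kolmogorov's criterion applies since $s/2<2/5$. Summing over dyadic scales of $\eps$ defines $\bz_L$ and proves \eqref{eq:noise1} and its periodic version.

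Finally, $z^\eps_L$ is the space-time convolution of $\dot W_L$ with a kernel independent of $L$. Shifting the Fourier contour bounds this kernel and its spatial derivatives by $C\eps^{-C}e^{-t/2-r_0|x|}$. As $\dot W_L=\dot W$ on the central box, the difference $z_L^\eps-z_\infty^\eps$ and its derivatives are $O(\eps^{-C}e^{-cL})$ in $L^p(\Omega)$ for $|x|\le L/4$. Elsewhere they are $O(\eps^{-C})$. The other components are obtained from the smooth field $z$ by products, resonant products and convolutions with $P_t$. Proposition \ref{prop:besov} and the same interpolation in time show that $\|\bz_L^\eps-\bz_\infty^\eps\|_{T,\varphi}$ is $O(\eps^{-C}e^{-c\sqrt L})$ in $L^p(\Omega)$. Combining this with \eqref{eq:noise1} for $\eps=e^{-c'\sqrt L}$, with $c'$ small, gives \eqref{eq:noise2}.
\end{proof}

Formally, $v=u-z$ starts from $v_0=u_0-z(0)$ and satisfies
\begin{equation}\label{eq:v}
(\partial_t-\Delta+1)(v-y)=z+v-v\cdot\nabla v-b(v,z).
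\end{equation}
Only the resonant part of $b(v,z)$ needs a definition. We look for $v$ in the form
\begin{equation}\label{eq:ansatz}
v=y-\sum_lv_l\prec Q_l+v^\sharp .
\end{equation}
For pairs $\bv=(v,v^\sharp)$ on $(0,T]$ we use the following norm, in which all spatial norms are weighted by $\varpi$:
\[
\|\bv\|_{T,\varpi}=\sup_{t}\Big(|v|_{-\gamma}+t^{\frac{s+\gamma}2}|v|_s+t^{\frac{1+2\kappa+\gamma}2}|v^\sharp|_{1+2\kappa}\Big)+\sup_{r<t}r^{\frac{s+\gamma}2}\frac{|v(t)-v(r)|_\infty}{(t-r)^{s/2}} .
\]
Put
\begin{align*}
\mathcal R&=X_0+b^\circ(v^\sharp,z)-\sum_lv_lX_l\\
&\quad-\sum_{l,m}\big(\mathsf C(v_l,Q_{l,m},\partial_mz)+\mathsf C(v_l,\partial_mQ_l,z_m)+z_m\circ(\partial_mv_l\prec Q_l)\big),\\
F&=z+v-v\cdot\nabla v-\mathcal R-\sum_l(\partial_lz\prec v_l+z_l\prec\partial_lv+\partial_lv\prec z_l),\\
H&=\sum_l\big(v_l\prec Q_l-\cI(v_l\prec\partial_lz)\big),\\
\Psi(\bv)&=\Big(y+P_t(v_0-y(0))-\sum_l\cI(v_l\prec\partial_lz)+\cI F,\ \ P_t(v_0-y(0))+H+\cI F\Big).
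\end{align*}

\begin{definition}\label{def:sol}
Let $\bz$ be an enhanced noise. We call $\bv$, and also $u=z+v$, a solution on $[0,T]$ if $\|\bv\|_{T,\pi_\delta}<\infty$ for all $\delta>0$ and $\Psi(\bv)=\bv$. A global solution of \eqref{eq1} is a solution on every $[0,T]$ with $\bz=\bz_\infty$.
\end{definition}

A fixed point of $\Psi$ satisfies \eqref{eq:ansatz}. By the semigroup property, its restriction to $(t_0,T]$ is a solution starting from $v(t_0)$, and the norm of the restriction is at most $\|\bv\|_{T,\varpi}$. If $\bz=\bz^\eps_L$, then $\mathcal R=b^\circ(v,z)$, and the fixed point equation is the mild form of \eqref{eq:v}. In that case $u$ is smooth in space for $t>0$, by parabolic regularity, and is a classical solution with the noise $\xi_L^\eps$.

\section{The existence of a local solution}

\begin{lemma}\label{lem:multi}
Let $\tau\le T$. The map $\Psi$ is the sum of two parts. The first is linear in $(v_0,\bz)$ and has norm at most $C(|v_0|_{-\gamma,\varpi}+\|\bz\|_{\tau,\varpi})$. The second is a finite sum of multilinear maps $\mathcal M$, each with at most three arguments equal to $\bv$ or $\bz$, such that
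\[
\|\mathcal M(f_1,\dots,f_m)\|_{\tau,\varpi_1\cdots\varpi_m}\le C\tau^{1/30}\prod_i\|f_i\|_{\tau,\varpi_i}.
\]
\end{lemma}

\begin{proof}
The first part consists of $y$ and $P_t(v_0-y(0))$, and is bounded by Proposition \ref{prop:besov}(iii). For the other terms we normalise the arguments to have norm one. Interpolation gives $|v(t)|_\infty\lesssim t^{-\gamma/2}$.

Suppose $|G(t)|_{\alpha_0}\le t^{-a}$ with $a<1$ and $\alpha_0<0$. For $\alpha_0\le\alpha<\alpha_0+2$ we have
\begin{equation}\label{eq:schauder}
t^{(\alpha+\gamma)/2}|\cI G(t)|_\alpha\lesssim t^{1-a+(\alpha_0+\gamma)/2}.
\end{equation}
The time H\"older seminorm is controlled by the case $\alpha=s$, since
\[
|\cI G(t)-\cI G(r)|_\infty\lesssim(t-r)^{s/2}\Big(|\cI G(r)|_s+\int_r^t(t-r')^{(\alpha_0-s)/2}(r')^{-a}\,dr'\Big).
\]

By Proposition \ref{prop:besov}(i),(ii), every term of $F$ satisfies the hypothesis with $\alpha_0=s-1-\kappa$ and $a=s+\gamma=11/12$. The exponent on the right of \eqref{eq:schauder} is then $1/24-\kappa/2>1/30$, and the values $\alpha=-\gamma,\,s,\,1+2\kappa$ are allowed. For $G=v_l\prec\partial_lz$ we take $\alpha_0=-1-\kappa$ and $a=\gamma/2$. The exponent is $(1-\kappa)/2$, and the values $\alpha=-\gamma,\,s$ are allowed.

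It remains to treat $H$. By the equation for $Q_l$, its $l$-th term equals $v_l(t)\prec P_tQ_l(0)$ plus the integral over $r\in(0,t)$ of
\[
(v_l(t)-v_l(r))\prec P_{t-r}\partial_lz(r)+\big[v_l(r)\prec P_{t-r}\partial_lz(r)-P_{t-r}(v_l(r)\prec\partial_lz(r))\big].
\]
By Proposition \ref{prop:besov}(i),(iii),(iv), the norm $|\cdot|_{1+2\kappa}$ of this expression is $O(r^{-(s+\gamma)/2}(t-r)^{(s-2-3\kappa)/2})$. Thus $|H(t)|_{1+2\kappa}\lesssim t^{-(\gamma+3\kappa)/2}$, which again gains the power $(1-\kappa)/2$.
\end{proof}

\begin{theorem}\label{thm:local}
There are $c,C>0$ with the following property. If $B\ge1$, $\tau\le cB^{-60}$ and $|v_0|_{-\gamma,1}+\|\bz\|_{\tau,1}\le B$, then there is a solution on $[0,\tau]$ with $\|\bv\|_{\tau,1}\le CB$. For two such sets of data,
\[
\|\bv-\bv'\|_{\tau,1}\le C\big(|v_0-v_0'|_{-\gamma,1}+\|\bz-\bz'\|_{\tau,1}\big).
\]
\end{theorem}

\begin{proof}
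By Lemma \ref{lem:multi}, $\Psi$ maps the ball of radius $CB$ into itself, with Lipschitz constant $O(\tau^{1/30}B^2)\le1/2$. It is also Lipschitz in the data, with a constant independent of $B$.
\end{proof}

The next estimate replaces finite speed of propagation.

\begin{proposition}\label{prop:stab}
Let $0\le\delta\le1$ and $B\ge1$. Let $\bv,\bv'$ be solutions on $[0,T]$ with enhanced noises $\bz,\bz'$, and suppose all four have norm at most $B$ in the weight $\pi_\delta$. Put $D_0=|v_0-v_0'|_{-\gamma,\varphi}+\|\bz-\bz'\|_{T,\varphi}$. Then, for every $R\ge1$,
\begin{equation}\label{eq:stab}
\|\bv-\bv'\|_{T,\varphi}\le\exp\big(C_T(BR^\delta)^{60}\big)\big(D_0+e^{-\sqrt R/2}\big).
\end{equation}
In particular, solutions are unique.
\end{proposition}

\begin{proof}
Splitting the supremum in $x$ at $|x|=R$ gives, for both kinds of norms,
\begin{equation}\label{eq:split}
\|f\|_{\varphi/\pi_\delta^2}\lesssim R^{2\delta}\|f\|_\varphi+e^{-\sqrt R/2}\|f\|_{\pi_\delta}.
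\end{equation}
Restart both solutions at $t_0$ and work on $[t_0,t_0+\tau]$. In each multilinear term of the difference, put the weight $\pi_\delta$ on the factors which are not differences. Lemma \ref{lem:multi} yields
\[
\|\bv-\bv'\|_\varphi\lesssim|(v-v')(t_0)|_{-\gamma,\varphi}+D_0+\tau^{1/30}B^2\big(\|\bv-\bv'\|_{\varphi/\pi_\delta^2}+\|\bz-\bz'\|_{\varphi/\pi_\delta^2}\big).
\]
Choose $\tau=c(BR^\delta)^{-60}$ with $c$ small. By \eqref{eq:split},
\[
\|\bv-\bv'\|_\varphi\le C\big(|(v-v')(t_0)|_{-\gamma,\varphi}+D_0+Be^{-\sqrt R/2}\big).
\]
We iterate this with $t_0=0,\tau/2,\tau,\dots$, which takes $O(1+T/\tau)$ steps. Recovering the norm on $[0,T]$ from these overlapping intervals costs a power of $1/\tau$. This proves \eqref{eq:stab}. For uniqueness, take $D_0=0$ and $\delta=1/200$, and let $R\to\infty$.
\end{proof}

Local solutions on overlapping intervals can therefore be glued together. Periodic data give a periodic solution, which can be continued as long as $|v(t)|_\infty$ stays bounded.

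\section{An a priori estimate on a large torus}

In this section all norms are unweighted.

\begin{theorem}\label{thm:torus}
Let $T,\delta>0$. There are $\delta_0>0$ and events $\Omega_L$, $L=2^n$, with $\PP(\Omega_L^c)=O(L^{-p})$ for every $p$, on which the following holds. For every $L$-periodic $u_0$ with $|u_0|_{-\gamma}\le L^{\delta_0}$, the solution with enhanced noise $\bz_L$ exists on $[0,T]$, and
\[
\|\bv\|_{T,1}+\|\bz_L\|_{T,1}\le L^\delta .
\]
\end{theorem}

We shall estimate the time in which $|v|_\infty$ doubles. Fix $A>0$ and a large integer $j$, and put
\begin{equation}\label{eq:param}
M=2^j,\qquad\tau=M^{-61},\qquad K=125/\theta,\qquad\eps=M^{-K}.
\end{equation}
We assume $L\le M^A$. An event is called \emph{negligible} if its probability is at most $C(p,A,T)M^{-p}$ for every $p$. Apart from these constants and the lower threshold for $j$, \emph{no constant in the four lemmas below depends on $A$ or $T$}.

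Divide $[0,T]$ into consecutive intervals $I$ of length $M^{-1/2}$, the last one possibly shorter. Let $\mu\in[M,Mj]$ and $N=\sqrt\mu$, and put
\[
\cU=\{V\in\mathbb C^d:|\operatorname{Re}V|<3M,\ |\operatorname{Im}V|<N\}.
\]
For $V\in\cU$ let $z_V$ and $y_V$ vanish at the left end of $I$ and solve, on $I$,
\[
(\partial_t+V\cdot\nabla-\Delta+\mu)z_V=\xi_L^\eps,\qquad(\partial_t+V\cdot\nabla-\Delta+\mu)y_V=-z_V\cdot\nabla z_V.
\]
These fields are holomorphic in $V$ and depend only on the noise during $I$.

Let $G=(z_V,\nabla\partial_Vz_V)$ and $\Lambda=(2\sqrt d)^{-1}\Z^d$. For a cube $\square$ of the grid $N^{-1}\Z^d$ and for $m\in\Lambda$ with $|Nm|\le2M$, define
\[
\cN(t,\square,m)=\Big(\fint_\square\fint_{\{V\in\mathbb C^d:|V-Nm|<N\}}|G(t,x,V)|^{2d}\,dV\,dx\Big)^{1/2d}.
\]
For $x_0\in\Z^d$ let $\cA(I,\mu,x_0)$ be the largest of the following three numbers:
\begin{itemize}
\item the number $1$;
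\item the supremum of $\cN(t,\square,m)$ over $t\in I$, these $m$, and cubes meeting $B(x_0,M^2)$;
\item the supremum of $\mu|\partial_V^2z_V(t,x)|$ over $t\in I$, $x\in B(x_0,M^2)$ and real $V$ with $|V|\le M$.
\end{itemize}

\begin{lemma}\label{lem:gauss}
Fix $\mu\in[M,Mj]$. Outside a negligible event, for all $I$ and all $(t,x,V)\in I\times\R^d\times\cU$,
\begin{equation}\label{eq:crude}
|z_L^\eps|+|z_V|+\eps|\nabla z_V|+N|y_V|+|\nabla y_V|+\eps|\nabla^2y_V|\le j^3 .
\end{equation}
Moreover, there are $C,c>0$, independent of $\mu$, such that for all $\lambda\ge C$ and all $p$,
\begin{equation}\label{eq:tail}
\PP\big(\cA(I,\mu,x_0)>\lambda\sqrt j\big)\le M^Ce^{-c\lambda^2j}+C_pM^{-p}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\mu_k=\mu+|k|^2$ and $s_k=\br k^{2-d}\mu_k^{-1}e^{-2\eps^2|k|^2}$. For $V\in\cU$ we have $|k\cdot\operatorname{Im}V|\le\mu_k/2$. Hence
\[
|k|^a\big|\partial_V^{a'}e^{-(\mu_k+ik\cdot V)t}\big|\lesssim\mu_k^{(a-a')/2}e^{-\mu_kt/4},
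\]
and $\nabla^a\partial_V^{a'}z_V$ has spectral density $O(\mu_k^{a-a'}s_k)$. The equal-time covariance $\E[z_V(t,x)\otimes z_V(t,x')]$ does not depend on $V$, and its Fourier transform is symmetric. By \eqref{eq:cancel}, $y_V$ lies in the second chaos. As in \eqref{eq:ydensity}, its density is $O(\mu_k^{-1}\int s_qs_{k-q}\,dq)$. Now
\[
\int s_k\,dk\lesssim j,\qquad\int_{|k|\le N}s_k\,dk\lesssim1,\qquad\eps^2\int\mu_ks_k\,dk\lesssim1,\qquad\mu^2\int\mu_k^{-2}s_k\,dk\lesssim1 .
\]
So at each point the fields in \eqref{eq:crude} are $O(j)$ in $L^2(\Omega)$, while $G=O(\sqrt j)$ and $\mu\partial_V^2z_V=O(1)$.

All these fields are $\frac12$-H\"older in $(t,x,V)$ with values in $L^p(\Omega)$, with constant $C_pM^C$. By Kolmogorov's criterion and Chebyshev's inequality, their $\frac14$-H\"older norms on $I\times B(x_0,2M^2)\times\cU$ are at most $M^{C+2}$, except with probability $C_pM^{-p}$. Up to an error $1/j$, all suprema over this set may therefore be taken over a net of $M^{C'}$ points.

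A variable in the first or second chaos with $L^2$ norm $O(j)$ exceeds $j^3/10$ with probability $O(e^{-cj^2})$. A union bound over the net, the intervals and the $L^d$ values of $x_0$ modulo $L$ gives \eqref{eq:crude}. The Gaussian tail gives the part of \eqref{eq:tail} concerning $\partial_V^2z_V$.

The quantity $\cN$ is a seminorm of a Gaussian field, and $\E\cN\lesssim\sqrt j$. We claim that its Lipschitz constant in Cameron--Martin directions is $O(1)$. Replace $\dot W_L$ by a function of unit $L^2$ norm. For each $t$ and $V$, the resulting field $G$ has Fourier coefficients $O(\sqrt{s_k}\,h_k)$, where $\int h_k^2\,dk\le1$. By the Cauchy--Schwarz inequality, the frequencies $|k|\le N$ contribute $O(1)$ in $L^\infty$. By the Hausdorff--Young and H\"older inequalities, the other frequencies contribute in $L^{2d}$ of one period at most
\[
C\Big(\int_{|k|>N}|k|^{-dq/2}\,dk\Big)^{1/q}\lesssim N^{-1/2},\qquad q=\frac{2d}{d-1}.
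\]
Since $|\square|^{-1/2d}=N^{1/2}$, the claim follows. The Gaussian concentration inequality \cite{Bog} gives $\PP(\cN>\E\cN+a)\le e^{-ca^2}$. A union bound over the cubes, the points $m$ and a net of times proves \eqref{eq:tail}.
\end{proof}

\begin{lemma}\label{lem:corr}
Assume \eqref{eq:crude}. For large $j$ there is a function $Z(t,x,V)$ on $I\times\R^d\times\cU$ which is smooth in $x$, holomorphic in $V$, real for real $V$, and solves
\begin{equation}\label{eq:Z}
\partial_tZ+(V+Z)\cdot\nabla Z-\Delta Z+\mu Z=\xi_L^\eps .
\end{equation}
For real $V$ with $|V|\le M$, this function and $Y=Z-z_V$ satisfy
\begin{equation}\label{eq:Zbounds}
|Z|\le2j^3,\qquad|\partial_VZ|\le\tfrac12,\qquad|Y|+|\nabla\partial_VY|+\mu|\partial_V^2Y|\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha=1/(100K)$ and $a=N^{1/10}$, and put
\[
\tn Y=\sup_{t\in I}\big(N^{1/2}|Y|_{2\alpha}+|Y|_{1+\alpha}\big).
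\]
Since $\eps^{-2\alpha}\le N^{1/25}$, interpolation in \eqref{eq:crude} gives $|z_V|_{2\alpha}\le a$ and $\tn{y_V}\le a$.

Let $\cI_V$ be the solution operator of $\partial_t+V\cdot\nabla-\Delta+\mu$ on $I$ with zero initial value. The corresponding semigroup is the product of $e^{t\Delta/2}$ and $e^{t(\Delta/2-V\cdot\nabla-\mu)}$. The kernel of the second factor has $L^1$ norm $\exp(t|\operatorname{Im}V|^2/2-\mu t)\le e^{-\mu t/2}$. Integrating the heat estimates in time, we obtain
\[
\tn{\cI_V\partial_lf}\lesssim\sup_t|f|_{2\alpha},\qquad\tn{\cI_Vf}\lesssim N^{-1/2}\sup_t|f|_\infty .
\]
Equation \eqref{eq:Z} with zero initial value is equivalent to
\[
Y=y_V-\cI_V\Big(\sum_l\partial_l(Y_lz_V)-z_V\diver Y+z_V\cdot\nabla Y+Y\cdot\nabla Y\Big).
\]
On the ball $\tn Y\le2a$, the right side has Lipschitz constant $O(aN^{-1/2})=O(N^{-2/5})$. It therefore has a fixed point in that ball. The Picard iterates converge uniformly in $V$, so $Y$ is holomorphic. It is smooth in $x$ by parabolic regularity, and
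\[
|Y|\lesssim N^{-2/5},\qquad|\nabla Y|\lesssim N^{1/10}.
\]
The set $\cU$ contains the complex ball of radius $N$ about each real $V$ with $|V|\le M$. Cauchy's inequalities on this ball give \eqref{eq:Zbounds}.
\end{proof}

Let $U$ be a real vector field with $|U|\le M/2$. By \eqref{eq:Zbounds} and the contraction principle, for each $t\in I$ the equation
\begin{equation}\label{eq:change}
U(x)=w(x)+Z(t,x,w(x))
\end{equation}
has a unique solution with $|w|\le M$. The value $w(x)$ is a $2$-Lipschitz function of $U(x)$.

Put $\psi(x)=M\br{x-x_0}$. Choose a smooth function $0\le\zeta\le1$ supported in $B(x_0,M^2)$, equal to $1$ on $B(x_0,M^2/2)$, with $|\nabla\zeta|\le1$. Define
\[
\vartheta=\zeta e^{-\psi/2\mu},\qquad\rho=e^{|w|^2/2\mu},\qquad E(t,U)=\mu\log\int_{\R^d}\vartheta^2\rho\,dx .
\]
Then
\begin{equation}\label{eq:Elip}
|E(t,U)-E(t,U')|\le2M|U-U'|_\infty .
\end{equation}
The following lemma is our substitute for the maximum principle.

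\begin{lemma}\label{lem:lyap}
There is $c_0\in(0,1)$, depending only on $d$, with the following property for large $j$. Assume \eqref{eq:crude} and
\begin{equation}\label{eq:small}
\cA(I,\mu,x_0)\le c_0\mu/M .
\end{equation}
Let $u$ be a classical solution with the noise $\xi_L^\eps$ on a subinterval of $I$, and suppose $|u|\le M/2$. Then
\[
\frac d{dt}E(t,u(t))\le C\mu^2 .
\]
\end{lemma}

\begin{proof}
Define $w$ by \eqref{eq:change} with $U=u(t)$. The equations for $u$ and $Z$ contain the same noise, which does not depend on $V$. So $u-Z(\cdot,\cdot,V)$ is $C^1$ in time, and by the implicit function theorem so is $w$.

Let $\cL=\partial_t+u\cdot\nabla-\Delta$. At $V=w$ we have $V+Z=u$. The chain rule and \eqref{eq:Z} therefore give
\[
(\mathrm{Id}+\partial_VZ)\cL w=\mu Z+2\sum_l(\partial_l\partial_VZ)\,\partial_lw+\sum_l\partial_V^2Z(\partial_lw,\partial_lw).
\]
Here and below, $Z$ and its partial derivatives are evaluated at $(t,x,w(t,x))$. On the support of $\vartheta$ we have $M|\partial_V^2Z|\le2c_0$, by \eqref{eq:Zbounds} and \eqref{eq:small}. Thus
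\begin{equation}\label{eq:wLw}
w\cdot\cL w\le\big(\tfrac18+Cc_0\big)|\nabla w|^2+\mu^2+CM^2\big(|Z|^2+|\nabla\partial_VZ|^2\big).
\end{equation}
Write $[f]=\int f\vartheta^2\rho\big/\int\vartheta^2\rho$, and set
\[
D=\big[|\nabla w|^2\big],\qquad J=\big[|\nabla\log\rho|^2\big],\qquad\Theta=\big[|Z|^2+|\nabla\partial_VZ|^2\big].
\]

\emph{Step 1: the weight.} We have $\int\vartheta^2\rho\gtrsim1$ and $|\nabla\psi|\le M$. Also $\rho e^{-\psi/\mu}\le\exp((M^2-M^3)/2\mu)$ wherever $\nabla\zeta\ne0$. Hence
\begin{equation}\label{eq:weight}
\int|\nabla\vartheta|^2\rho\lesssim\frac{M^2}{\mu^2}\int\vartheta^2\rho .
\end{equation}

\emph{Step 2: differentiation of $E$.} A direct computation gives
\[
\cL\rho=\mu^{-1}\rho\,(w\cdot\cL w-|\nabla w|^2)-\rho|\nabla\log\rho|^2 .
\]
We integrate $\partial_t\rho=\cL\rho+\Delta\rho-(w+Z)\cdot\nabla\rho$ against $\vartheta^2$, using
\begin{align*}
\int\vartheta^2\Delta\rho&\le\tfrac14\int\vartheta^2\rho|\nabla\log\rho|^2+4\int|\nabla\vartheta|^2\rho,\\
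-\int\vartheta^2w\cdot\nabla\rho&\le\int\vartheta^2\rho\diver w+2M\int\vartheta|\nabla\vartheta|\rho,\\
-\int\vartheta^2Z\cdot\nabla\rho&\le\tfrac14\int\vartheta^2\rho|\nabla\log\rho|^2+\int\vartheta^2\rho|Z|^2 .
\end{align*}
We have $\mu[\diver w]\le D/8+C\mu^2$ and $M\le\mu\le M^2$. With \eqref{eq:wLw} and \eqref{eq:weight}, this yields
\begin{equation}\label{eq:dE}
\frac{dE}{dt}\le-\big(\tfrac34-Cc_0\big)D-\tfrac12\mu J+C\mu^2+CM^2\Theta .
\end{equation}

\emph{Step 3: localisation in position and velocity.} Choose $\chi\in C_c^\infty(B(0,\frac12))$ with $\sum_{m\in\Lambda}\chi(\cdot-m)^2=1$. Put
\[
f_m=\vartheta\sqrt\rho\,\chi(w/N-m),\qquad g_m(x)=\sup_{|V-Nm|\le N/2}|G(t,x,V)| .
\]
Only indices with $|Nm|\le2M$ occur. Since $|G|^{2d}$ is subharmonic in $V$, we have $(\fint_\square g_m^{2d})^{1/2d}\lesssim\cA$ on every cube meeting the support of $\vartheta$. H\"older's inequality and the embedding $H^1\subset L^{2d/(d-1)}$, rescaled to a cube of side $1/N$, give
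\[
\int_\square f_m^2g_m^2\lesssim\cA^2\int_\square\big(f_m^2+\mu^{-1}|\nabla f_m|^2\big).
\]
Moreover, $\sum_mf_m^2=\vartheta^2\rho$ and
\[
\sum_m|\nabla f_m|^2\lesssim|\nabla\vartheta|^2\rho+\vartheta^2\rho\big(|\nabla\log\rho|^2+\mu^{-1}|\nabla w|^2\big).
\]
We sum over $\square$ and $m$, using \eqref{eq:weight}, and bound the contribution of $Y$ by \eqref{eq:Zbounds}. The result is
\[
\Theta\lesssim\cA^2\big(1+J/\mu+D/\mu^2\big).
\]
By \eqref{eq:small}, $M^2\Theta\lesssim c_0^2(\mu^2+\mu J+D)$. For small $c_0$, the lemma follows from \eqref{eq:dE}.
\end{proof}

We now return to the singular equation.

\begin{lemma}\label{lem:double}
There is $c_1>0$, independent of $A$ and $T$, such that the following holds outside a negligible event. Let $v$ be any $L$-periodic solution with enhanced noise $\bz_L$, defined on $[t_0-\tau,t_1]\subset(0,T]$. Suppose that $|v|_\infty\le M/4$ on this interval, $|v(t_0)|_\infty\le M/8$ and $|v(t_1)|_\infty=M/4$. Then $t_1-t_0\ge c_1/j$.
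\end{lemma}

\begin{proof}
\emph{Step 1: the event.} By \eqref{eq:tail} there is $\lambda_0\ge1$, independent of $A$ and $T$, such that $\PP(\cA>\lambda_0\sqrt j)\le1/M$ for large $j$ and every $\mu\in[M,Mj]$. Put
\[
\mu'=c_0^{-1}\lambda_0M\sqrt j,\qquad\mu''=Mj .
\]
Call $I$ \emph{bad for $x_0$} if \eqref{eq:small} fails with $\mu=\mu'$. For fixed $x_0$ these events are independent, and each has probability at most $1/M$. So the probability that at least $j$ intervals are bad for $x_0$ is at most $((T\sqrt M+1)/M)^j$. By \eqref{eq:tail} with $\lambda=c_0\sqrt j$, the failure of \eqref{eq:small} with $\mu=\mu''$ is negligible.

There are at most $M^{Ad}$ values of $x_0$ modulo $L$. By Lemma \ref{lem:gauss} and Theorem \ref{thm:noise}, the following therefore hold outside a negligible event:
\begin{enumerate}
\item[(a)] for every $x_0$, fewer than $j$ intervals are bad;
\item[(b)] for every $x_0$ and $I$, condition \eqref{eq:small} holds with $\mu=\mu''$;
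\item[(c)] the bound \eqref{eq:crude} holds with $\mu=\mu'$ and with $\mu=\mu''$;
\item[(d)] $\|\bz_L\|_{T,1}\le M$ and $\|\bz_L-\bz_L^\eps\|_{T,1}\le M\eps^\theta$.
\end{enumerate}

\emph{Step 2: one interval.} Let $x_0\in\Z^d$ be nearest to a point where $|v(t_1)|=M/4$. On each $I$ take $\mu=\mu''$ if $I$ is bad for $x_0$, and $\mu=\mu'$ otherwise. Then \eqref{eq:small} holds on every $I$. For $t\in I\cap[t_0,t_1]$ put
\[
\mathcal E(t)=E\big(t,v(t)+z_L^\eps(t)\big).
\]
Let $t<t'\le t+\tau$ belong to $I\cap[t_0,t_1]$. Let $v^\eps$ be the solution with enhanced noise $\bz_L^\eps$ which equals $v$ at time $t-\tau$. Theorem \ref{thm:local} applies with $B=CM$, and shows that on $[t,t']$
\[
|v^\eps-v|_\infty\lesssim\tau^{-1}M\eps^\theta,\qquad|v|_s\lesssim M\tau^{-1/2}\le M^{32}.
\]
The function $v^\eps+z_L^\eps$ is a classical solution bounded by $M/2$ on $[t,t']$. Lemma \ref{lem:lyap} and \eqref{eq:Elip} give
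\[
\mathcal E(t')\le\mathcal E(t)+C\mu^2(t'-t)+C\tau^{-1}M^2\eps^\theta .
\]
At most $1/\tau$ such steps cover $I$, and $\tau^{-2}M^2\eps^\theta=1/M$ by \eqref{eq:param}. Hence
\begin{equation}\label{eq:oneint}
\mathcal E(t')\le\mathcal E(t)+C\mu^2(t'-t)+1\qquad\text{for all }t<t'\text{ in }I\cap[t_0,t_1].
\end{equation}

\emph{Step 3: summation.} To pass from one interval to the next we use
\[
\mathcal S(t)=\sup_x\big(\tfrac12|v(t,x)|^2-\psi(x)\big),
\]
which depends on neither $I$ nor $\mu$. The supremum is attained in $B(x_0,M)$. By the bound on $|v|_s$, the function in brackets varies by $O(1)$ on balls of radius $M^{-60}$. Also $|w-v|\le3j^3$, by \eqref{eq:crude} and \eqref{eq:Zbounds}.

Bound the integral in $E$ from above using the volume of $B(x_0,M^2)$. Bound it from below using a ball of radius $M^{-60}$ about the maximum point. We find
\[
|\mathcal E(t)-\mathcal S(t)|\lesssim Mj^3+\mu j\lesssim Mj^3 .
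\]
Now sum \eqref{eq:oneint} over the intervals. There are at most $T\sqrt M+1$ of them, and the bad ones have total length at most $jM^{-1/2}$. We obtain
\[
\mathcal S(t_1)\le\mathcal S(t_0)+C(\mu')^2(t_1-t_0)+C(\mu'')^2jM^{-1/2}+C(T\sqrt M+1)Mj^3 .
\]
The last two terms are $o(M^2)$. Finally, $\mathcal S(t_0)\le M^2/128$, $\mathcal S(t_1)\ge M^2/32-CM$ and $(\mu')^2=c_0^{-2}\lambda_0^2M^2j$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $\delta_0>0$ be small, and put
\[
B=L^{\delta_0},\qquad j_0=\lceil10\delta_0n\rceil,\qquad j_1=\lceil j_0e^{T/c_1}\rceil+1 .
\]
For $j\ge j_0$ we have $L\le M^A$ with $A=1/(10\delta_0)$. Let $\Omega_L$ be the event that $\|\bz_L\|_{T,1}\le B$ and that the conclusion of Lemma \ref{lem:double} holds for $j_0\le j\le j_1$. For the finitely many small $L$ we take $\Omega_L$ empty. Since $2^{j_0}\ge B^{10}$, we have $\PP(\Omega_L^c)=O(L^{-p})$ for every $p$.

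By Theorem \ref{thm:local}, the solution exists up to $\tau_0=cB^{-60}$. On $[\tau_0/2,\tau_0]$ it satisfies
\[
|v|_\infty\lesssim B\tau_0^{-\gamma/2}\lesssim B^{17/2},
\]
which is less than $2^{j_0}/8$ for large $L$. Note also that $2^{-61j_0}\le\tau_0/2$.

Let $t_j$ be the first time after $\tau_0$ at which $|v|_\infty=2^j/8$. Suppose $t_{j_1}$ were reached in $[0,T]$. Then Lemma \ref{lem:double} would give
\[
T\ge\sum_{j=j_0}^{j_1-1}(t_{j+1}-t_j)\ge c_1\log(j_1/j_0)>T,
\]
which is impossible. So the solution exists on $[0,T]$, and $|v|_\infty\le2^{j_1}$ on $[\tau_0/2,T]$. Applying Theorem \ref{thm:local} on overlapping intervals of length $c2^{-60j_1}$, we obtain
\[
\|\bv\|_{T,1}\le C_T2^{Cj_1}\le C_T'\,L^{10C\delta_0\exp(T/c_1)} .
\]
The constants $C$ and $c_1$ do not depend on $A$, and hence not on $\delta_0$. It remains to choose $\delta_0$ small.
\end{proof}

\begin{remark}
For fixed $L$, Lemma \ref{lem:double} holds almost surely for all large $j$, by the Borel--Cantelli lemma. Since $\sum1/j=\infty$, the periodic problem is globally well posed as well.
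\end{remark}

\section{The existence of a global solution in the whole space}

\begin{theorem}\label{thm:main}
Let $d\ge2$ and let Assumption \ref{ass} hold. On an event of probability one, equation \eqref{eq1} has a unique global solution $u=z+v$ for every $u_0\in\cD$. Furthermore, the following hold for all $T,\delta>0$ and $1\le p<\infty$.
\begin{enumerate}
\item[(a)] On this event, $u_0\mapsto\bv$ is continuous from $\cD$ to the norm $\|\cdot\|_{T,\pi_\delta}$.
\item[(b)] If $u_0$ is deterministic, then $\E\|\bv\|^p_{T,\pi_\delta}<\infty$. In particular,
\[
\E\sup_{0<t\le T}\ \sup_{x\in\R^d}\Big(t^{1/8}\br x^{-\delta}|(u-z)(t,x)|\Big)^p<\infty .
\]
\item[(c)] If $u_0$ is deterministic, then the equation with the noise $e^{\eps^2\Delta}\xi$ has a global classical solution $u^\eps$ starting from $u_0$, and
\[
\lim_{\eps\to0}\E\sup_{0<t\le T}|u^\eps(t)-u(t)|^p_{-\gamma,\pi_\delta}=0 .
\]
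\end{enumerate}
\end{theorem}

\begin{proof}
Uniqueness was shown in Proposition \ref{prop:stab}. Fix $T$ and $\delta$, and put $\delta'=\min(\delta/4,1/300)$. Let $\delta_0$ and $\Omega_L$ be given by Theorem \ref{thm:torus} for $T$ and $\delta'$. By \eqref{eq:noise2} we may also require that
\[
\|\bz_L-\bz_\infty\|_{T,\varphi}\le e^{-c\sqrt L}\qquad\text{on }\Omega_L .
\]

Take a smooth function $\zeta_0$ supported in $[-\frac13,\frac13]^d$ and equal to $1$ on $[-\frac14,\frac14]^d$. Let $u_{0,L}$ be the $L$-periodic extension of $\zeta_0(\cdot/L)u_0$. By Proposition \ref{prop:besov}(v), for all large $L$,
\begin{equation}\label{eq:data}
|u_{0,L}|_{-\gamma,1}\le L^{\delta_0},\qquad|u_{0,L}-u_0|_{-\gamma,\varphi}\le e^{-c\sqrt L}.
\end{equation}
The threshold for $L$ is uniform over bounded subsets of $\cD$. Let $L_0$ be the smallest dyadic number such that $\Omega_L$ and \eqref{eq:data} hold for all dyadic $L\ge L_0$. It is almost surely finite. For deterministic $u_0$, all its moments are finite.

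For $L\ge L_0$, the periodic solution $\bv_L$ exists on $[0,T]$, and $\|\bv_L\|_{T,1}\le L^{\delta'}$. Apply \eqref{eq:stab} to $\bv_L$ and $\bv_{2L}$ with the weight $\pi_0=1$, and let $R\to\infty$. Since $60\delta'\le1/5$,
\[
\|\bv_{2L}-\bv_L\|_{T,\varphi}\lesssim\exp\big(C_TL^{1/5}-c\sqrt L\big).
\]
Splitting the supremum in $x$ at $|x|=\sqrt L$, we deduce
\[
\|\bv_{2L}-\bv_L\|_{T,\pi_\delta}\lesssim e^{2L^{1/4}}\|\bv_{2L}-\bv_L\|_{T,\varphi}+L^{-\delta/2}L^{\delta'}\lesssim L^{-\delta/4}.
\]
Hence $\bv_L$ converges in the weight $\pi_\delta$ to a limit $\bv$, and
\begin{equation}\label{eq:final}
\|\bv\|_{T,\pi_\delta}\le L_0^{\delta'}+C .
\end{equation}
The same splitting shows that $\bz_L\to\bz_\infty$ and $u_{0,L}\to u_0$ in this weight. By Lemma \ref{lem:multi} we can pass to the limit in the equation $\Psi(\bv_L)=\bv_L$.

Let $T$ and $1/\delta$ run through the positive integers. The limit does not depend on these choices, and the exceptional null set does not depend on $u_0$. This proves existence, and (b) follows from \eqref{eq:final}.

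To prove (a), let $u_0^{(n)}\to u_0$ in $\cD$. By \eqref{eq:final}, the solutions are bounded in every weight $\pi_\delta$, uniformly in $n$. Use \eqref{eq:stab} with $\delta=1/200$, and let first $n\to\infty$ and then $R\to\infty$. This gives convergence in the weight $\varphi$. Together with boundedness in the weight $\pi_{\delta/2}$, it implies convergence in the weight $\pi_\delta$.

For (c), note that the symbols $\sigma(k)e^{-\eps^2k\cdot k}$ satisfy Assumption \ref{ass} uniformly in $\eps\le1$. Their enhanced noise is $\bz_\infty^\eps$. So $u^\eps$ exists and is classical, and the bounds in (b) are uniform in $\eps$. By \eqref{eq:noise1}, the argument used for (a) gives convergence in probability. The uniform moment bounds turn it into convergence in $L^p(\Omega)$.
\end{proof}

\begin{remark}
We have $u(t)\in\cD$ for every $t$, so the solutions form a global stochastic flow on $\cD$. By uniqueness, this flow commutes with spatial translations. If $u_0$ is independent of the noise and has a translation invariant law, then the law of $u(t)$ is translation invariant as well. In particular, the fluid initially at rest evolves into a homogeneous random field whose local averages have all moments finite.
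\end{remark}

\begin{question}
Does Theorem \ref{thm:main} hold for space-time white noise in dimension three? Our proof uses the logarithmic size of the variance of $z_V$. For rougher noise, the doubling times that it provides are summable.
\end{question}

\begin{question}
Our bounds are uniform neither in time nor in $\nu$. Does the gradient of the homogeneous solution converge in law as $t\to\infty$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BBF} I. Bailleul, F. Bernicot, D. Frey, \emph{Space-time paraproducts for paracontrolled calculus, 3d-PAM and multiplicative Burgers equations}, arXiv:1506.08773.

\bibitem{BK} J. Bec, K. Khanin, \emph{Burgers turbulence}, Phys. Rep. 447 (2007).

\bibitem{BCJ} L. Bertini, N. Cancrini, G. Jona-Lasinio, \emph{The stochastic Burgers equation}, Comm. Math. Phys. 165 (1994).

\bibitem{Bog} V. I. Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.

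\bibitem{BC} B. Bringmann, S. Cao, \emph{Global well-posedness of the stochastic Abelian-Higgs equations in two dimensions}, preprint, 2024.

\bibitem{BDZZ} Z. Brze\'zniak, Z. Dong, S. Zhang, G. Zhou, \emph{Global well-posedness and backward uniqueness of stochastic 3D Burgers equation with randomized $\mathbb L^2$ initial data}, arXiv:2611.41130.

\bibitem{BGN} Z. Brze\'zniak, B. Goldys, M. Neklyudov, \emph{Multidimensional stochastic Burgers equation}, SIAM J. Math. Anal. 46 (2014); arXiv:1202.3230.

\bibitem{CC} R. Catellier, K. Chouk, \emph{Paracontrolled distributions and the 3-dimensional stochastic quantization equation}, Ann. Probab. 46 (2018).

\bibitem{CFW} A. Chandra, G. L. Feltes, H. Weber, \emph{A priori bounds for the generalised parabolic Anderson model}, arXiv:2402.05544.

\bibitem{DDT} G. Da Prato, A. Debussche, R. Temam, \emph{Stochastic Burgers' equation}, NoDEA 1 (1994).

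\bibitem{Dun} A. Dunlap, \emph{Existence of stationary stochastic Burgers evolutions on $\R^2$ and $\R^3$}, Nonlinearity 33 (2020).

\bibitem{DGR} A. Dunlap, C. Graham, L. Ryzhik, \emph{Stationary solutions to the stochastic Burgers equation on the line}, Comm. Math. Phys. 382 (2021).

\bibitem{ES} S. Esquivel, F. Schwarzfischer, \emph{A priori bounds for the generalized parabolic Anderson model in the full subcritical regime}, arXiv:2608.22911.

\bibitem{GIP} M. Gubinelli, P. Imkeller, N. Perkowski, \emph{Paracontrolled distributions and singular PDEs}, Forum Math. Pi 3 (2015).

\bibitem{GN} I. Gy\"ongy, D. Nualart, \emph{On the stochastic Burgers' equation in the real line}, Ann. Probab. 27 (1999).

\bibitem{HL} M. Hairer, C. Labb\'e, \emph{A simple construction of the continuum parabolic Anderson model on $\R^2$}, Electron. Commun. Probab. 20 (2015).

\bibitem{HR} M. Hairer, T. Rosati, \emph{Global existence for perturbations of the 2D stochastic Navier--Stokes equations with space-time white noise}, Ann. PDE 10 (2024); arXiv:2301.11059.

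\bibitem{KL} A. A. Kiselev, O. A. Ladyzhenskaya, \emph{On the existence and uniqueness of the solution of the nonstationary problem for a viscous, incompressible fluid}, Izv. Akad. Nauk SSSR Ser. Mat. 21 (1957).

\bibitem{MP} J. Martin, N. Perkowski, \emph{Paracontrolled distributions on Bravais lattices and weak universality of the 2d parabolic Anderson model}, Ann. Inst. Henri Poincar\'e Probab. Stat. 55 (2019).

\bibitem{MW} J.-C. Mourrat, H. Weber, \emph{Global well-posedness of the dynamic $\Phi^4$ model in the plane}, Ann. Probab. 45 (2017).

\bibitem{MWX} J.-C. Mourrat, H. Weber, W. Xu, \emph{Construction of $\Phi^4_3$ diagrams for pedestrians}, in: From Particle Systems to Partial Differential Equations, Springer, 2017.

\bibitem{OW} F. Otto, H. Weber, \emph{Quasilinear SPDEs via rough paths}, Arch. Ration. Mech. Anal. 232 (2019).

\bibitem{PR} N. Perkowski, T. Rosati, \emph{The KPZ equation on the real line}, Electron. J. Probab. 24 (2019).

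\bibitem{Unt} J. Unterberger, \emph{Global existence and smoothness for solutions of viscous Burgers equation. (2) The unbounded case: a characteristic flow study}, preprint, 2015.

\bibitem{ZZZ} X. Zhang, R. Zhu, X. Zhu, \emph{Singular HJB equations with applications to KPZ on the real line}, Probab. Theory Related Fields 183 (2022).

\bibitem{ZZ} R. Zhu, X. Zhu, \emph{Three-dimensional Navier--Stokes equations driven by space-time white noise}, J. Differential Equations 259 (2015).

\end{thebibliography}
\end{document}
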